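\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ep}{\epsilon}

\title[Smooth hypersurfaces of prescribed curvature]{Sharp Existence and Regularity for Hypersurfaces with Prescribed Curvature and Asymptotic Boundary in Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under a monotonicity condition on the prescribed function, we characterize the bounded $C^2$ domains that carry a smooth complete graph of prescribed $k$th Weingarten curvature in $\mathbb H^{n+1}$. Weak solutions are smooth when the asymptotic boundary is $C^{1,\alpha}$ with $\alpha>1-2/k$, and this exponent is optimal for $k\ge3$. We also solve the constant curvature problem of Guan and Spruck for every $\sigma\in(0,1)$.
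\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H^{n+1}=\{(x,t)\in\R^n\times\R: t>0\}$, $n\ge2$, carry the metric $t^{-2}(dx^2+dt^2)$. Let $\Omega\subset\R^n$ be a bounded domain with boundary $\Gamma$, and let $0<\psi\in C^\infty(\mathbb H^{n+1})$. We study the asymptotic Plateau type problem
\begin{equation}\label{P}
f(\kappa[u])=\psi(x,u),\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Gamma,
\end{equation}
for $u\in C^0(\overline\Omega)$. Here $\kappa[u]$ denotes the hyperbolic principal curvatures of the graph for the upward normal, and $f=\sigma_k^{1/k}$ on the cone $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$, $1\le k\le n$. The graph of a solution is complete. A positive $C^2$ function $u$ is \emph{admissible} if $\kappa[u]\in\Gamma_k$. We put $f=0$ outside $\Gamma_k$. Then $C^2$ solutions are admissible, and viscosity solutions have their usual meaning.

For smooth $\Gamma$, Sui and Sun \cite{SS1}, building on \cite{Sui}, obtained a locally Lipschitz solution of \eqref{P} as a limit of smooth solutions on subdomains. They assume that there is an admissible subsolution $\underline u$ with regular level sets. For $k<n$ they also assume
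\begin{equation}\label{mono}
\psi_t-\psi/t\ge0,
\end{equation}
that $-\lambda(D^2\underline u)\in\Gamma_{k+1}$ near $\Gamma$, and certain compatibility conditions. Their solution is smooth if $k=1$ or $k=n=2$. They ask for its optimal regularity, and whether nonsmooth solutions exist. In \cite{SS2} they proved smoothness for $k=n$ on uniformly convex domains and for $k<n$ on balls. Jiao and Jiao \cite{JJ} refined that work, still presupposing a suitable admissible function above the solution.

Our first theorem needs no subsolution. Let $\kappa'$ denote the principal curvatures of $\Gamma$ for the interior normal.

\begin{thm}\label{T1}
Let $1\le k\le n$ and $\Gamma\in C^2$, and assume \eqref{mono}. Then \eqref{P} has a solution $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ if and only if
\begin{equation}\label{serrin}
f(-\kappa'(y),0)\le\lim_{t\to0^+}\frac{\psi(y,t)}t\qquad\text{for all }y\in\Gamma.
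\end{equation}
The solution is unique. If \eqref{serrin} fails, there is no viscosity solution either.
\end{thm}

Condition \eqref{serrin} is of the type introduced by Serrin \cite{Se}. It holds for every $\psi$ if $\Gamma$ has nonnegative mean curvature, and for every $\Gamma$ if $k=n$. For $k<n$, assumption \eqref{mono} cannot be dropped, even on a ball and in the presence of a subsolution (Example \ref{ex}).

The next theorem answers the questions of \cite{SS1}.

\begin{thm}\label{T2}
Let $\Gamma\in C^{1,\alpha}$ with $\alpha>1-2/k$; if $k=1$, let $\Gamma$ be arbitrary. Let $u\in C^0(\overline\Omega)$ be positive in $\Omega$ and zero on $\Gamma$. Then $u$ is a smooth solution of \eqref{P} in each of the following cases.
\begin{enumerate}
\item[(a)] On compact subsets of $\Omega$, $u$ is the uniform limit of smooth solutions of $f(\kappa[u_j])=\psi(x,u_j)$ with uniformly bounded gradients.
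\item[(b)] Condition \eqref{mono} holds and $u$ is a viscosity solution.
\end{enumerate}
For $3\le k\le n$, both statements are false when $\alpha=1-2/k$.
\end{thm}

By (a), \emph{the weak solution of \cite{SS1} is smooth for every $k$}. This includes the case $k=n$, in which \eqref{mono} is not assumed. We do not know whether any regularity of $\Gamma$ is needed when $k=2$.

Our curvature estimate also applies to constant $\psi=\sigma$. Guan and Spruck \cite{GS} consider smooth symmetric concave functions $f$, homogeneous of degree one, on an open symmetric convex cone $\mathcal K\supset\Gamma_n$. They require $f>0$ and $f_i>0$ in $\mathcal K$, $f=0$ on $\partial\mathcal K$, and $f(1,\dots,1)=1$. They also require $\lim_{R\to\infty}f(\lambda_1,\dots,\lambda_n+R)\ge1+\ep_0$ uniformly near $(1,\dots,1)$, for some $\ep_0>0$. They solved \eqref{P} on mean convex domains for $\sigma>\sigma_0\approx0.37$, and expected the same for all $\sigma\in(0,1)$. The full range is known for $\mathcal K=\Gamma_n$ \cite{GSX}, for $\sigma_{n-1}$ \cite{Lu}, for every $\sigma_k$ \cite{MY,Wa}, and for $p$-convex hypersurfaces \cite{ShS}.

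\begin{thm}\label{T3}
Let $f$ be any function as in the preceding paragraph, and let $\Gamma$ be smooth with nonnegative mean curvature. For every $\sigma\in(0,1)$, problem \eqref{P} with $\psi=\sigma$ has a solution $u\in C^\infty(\Omega)\cap C^{0,1}(\overline\Omega)$ with $\kappa[u]\in\mathcal K$ and $\sup_\Omega|\kappa[u]|<\infty$.
\end{thm}

All three theorems use a Pogorelov type estimate. We prove it by the method of Sheng, Urbas and Wang \cite{SUW}, with an admissible comparison function as in \cite{CW,SS2,JJ}. We identify the tangent planes of the two graphs as Qiu and Yan \cite{QY} and Zhou \cite{Zh} do in Euclidean space.

The main work is to construct the comparison function. It approximates the solution of the homogeneous equation, and we obtain it from a penalized obstacle problem on a torus, so no boundary second derivative estimate is needed. If $\Gamma$ is smoothed at scale $r$, a cancellation in Lemma \ref{simons} lets us bound the curvature of this function by $Cr^{\alpha-1}$. This separates it from $u$ by $cr^{(k-1)(1-\alpha)}$, while the smoothing costs $Cr^{1+\alpha}$. The gain exceeds the cost precisely when $\alpha>1-2/k$. This exponent goes back to the examples of Pogorelov and Urbas \cite{Ur}, which we adapt. For Hessian equations, separation from the homogeneous solution and averaging at scale $r$ appear in \cite{Ly} and \cite{JLZ}, respectively.

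Sections 2 and 3 contain the a priori estimates, Section 4 the existence theory on the torus, and Section 5 the comparison function. Theorems \ref{T2}, \ref{T1} and \ref{T3} are proved in Sections 6, 7 and 8.

\section{$C^1$ estimate}

\subsection{Preliminaries}
From now on the geometry is Euclidean. Let $\Sigma$ be the graph of $v>0$, with upward unit normal $\nu$, second fundamental form $h$ and principal curvatures $\lambda_1\ge\dots\ge\lambda_n$. Let $\mathbf e$ be the vertical unit vector, $\theta=\nu\cdot\mathbf e$ and $\phi=\theta/t$. A scalar added to a vector is added to each entry. Since $\kappa=t\lambda+\theta$, equation \eqref{P} reads $f(\mu)=\psi/t$ with $\mu=\lambda+\phi$. The entries of $\mu=\mu[v]$ are the eigenvalues of
\begin{equation}\label{matrix}
\theta\,\gamma D^2v\,\gamma+\frac\theta vI=\frac\theta{2v}\,\gamma D^2(v^2+|x|^2)\gamma,\qquad \gamma=(I+Dv\otimes Dv)^{-1/2}.
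\end{equation}
We consider the more general equation
\begin{equation}\label{E}
f(\mu-P)=\Psi,
\end{equation}
where $P\ge0$ and $\Psi>0$ are smooth functions of $(x,t)$. For $\Psi=\psi/t$, condition \eqref{mono} says that $\partial_t\Psi\ge0$.

At a local maximum of $v-\tilde v$, \eqref{matrix} gives
\begin{equation}\label{touch}
\mu[v]\le\mu[\tilde v]-\theta\,(1/\tilde v-1/v).
\end{equation}
This yields the \emph{comparison principle}: if $\partial_t\Psi,\partial_tP\ge0$, a subsolution minus a supersolution has no positive local maximum. One of the two may be taken in the viscosity sense.

Fix $R$ with $\overline\Omega\subset B_R(0)$, and put $H=R+1$ and $\T=\R^n/(4R\mathbb Z)^n$. The function $1+\sqrt{R^2-|x|^2}$ has $\mu<0$. Hence we have the \emph{height bound}: a subsolution on an open subset of $B_R(0)$ that is at most $1$ on the boundary is at most $H$.

At $\xi\in\Gamma_k$ with $\xi_1\ge\dots\ge\xi_n$, put $f_i=\partial f/\partial\xi_i$ and $T=\sum f_i$. It is standard that $0<f_1\le\dots\le f_n$, $T\ge f(1,\dots,1)\ge1$, and
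\begin{equation}\label{alg}
f_i\ge T/n\ \text{ if }\xi_i\le0,\qquad T\le C(n)(\xi_1/f)^{k-1}.
\end{equation}
We also need
\begin{equation}\label{quarter}
f_1\le T/4\qquad\text{if }k\ge2\text{ and }f\le\xi_1/4.
\end{equation}
This is clear for $n\ge4$. For $k=n$ we have $f_1/f_n=\xi_n/\xi_1\le f/\xi_1$. For $(n,k)=(3,2)$ the claim means $\xi_2+\xi_3\le\xi_1$. If this failed, then $\xi_3>0$ and $\sigma_2>\xi_1^2$.

Let $\Sigma$ satisfy \eqref{E}, and let $e_1,\dots,e_n$ be an orthonormal principal frame at a point. Subscripts on functions and on $h$ denote covariant derivatives on $\Sigma$, and $D$ is the ambient derivative. We evaluate $f_i$ at $\mu-P$ and put
\[
S=\sum f_i\mu_i=\Psi+TP,\qquad Q=\sum f_i\mu_i^2,\qquad E=D\Psi+T\,DP,
\]
\[
\cL=\sum f_i\nabla_{ii}-\frac Tt\nabla t\cdot\nabla,\qquad \cJ=\cL+Q-2\phi S-E\cdot\nu .
\]
Note that
\begin{equation}\label{basic}
\theta_i=-\lambda_it_i,\qquad\phi_i=-\mu_it_i/t,\qquad \sum f_i\lambda_i^2-T\phi^2=Q-2\phi S.
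\end{equation}

\begin{lemma}\label{ident}
For any function $m(x,t)$,
\begin{equation}\label{Lm}
\cL m=\sum f_iD^2m(e_i,e_i)+S\,Dm\cdot\nu-\frac Tt\partial_tm.
\end{equation}
Moreover
\begin{equation}\label{Jnu}
\cJ\nu=-E-\frac{T\phi}t\,\mathbf e.
\end{equation}
If $v,P,\Psi$ depend on a parameter, then $\cJ(\theta\dot v)=\dot\Psi+T\dot P$.
\end{lemma}

\begin{proof}
For \eqref{Lm}, use $m_{ii}=D^2m(e_i,e_i)+\lambda_iDm\cdot\nu$, $\sum f_i\lambda_i=S-T\phi$ and $\nabla t=\mathbf e-\theta\nu$. Differentiating \eqref{E} gives
\begin{equation}\label{diff}
\sum_if_ih_{iij}=E\cdot e_j-T\phi_j .
\end{equation}
Since $\nu_i=-\lambda_ie_i$ and $\nu_{ii}=-\sum_jh_{iij}e_j-\lambda_i^2\nu$, \eqref{Jnu} follows from \eqref{diff} and \eqref{basic}. Finally, a variation with normal speed $\varphi=\theta\dot v$ changes the shape operator by $\nabla^2\varphi+h^2\varphi$, and changes $\phi$ by $-\nabla t\cdot\nabla\varphi/t-\phi^2\varphi$.
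\end{proof}

In particular,
\begin{equation}\label{Lt}
\cL t^p=pt^{p-2}\Big((p-1)\sum f_it_i^2-T+t\theta S\Big).
\end{equation}

\subsection{Gradient estimate}
The following is a variant of the estimates in \cite{SS1}.

\begin{lemma}\label{grad}
Let $\Sigma$ satisfy \eqref{E}, and let $t_*\ge0$, $\Lambda\ge1$. Suppose that $\Sigma\cap\{t\ge t_*\}$ is compact, and that on it $t\le\Lambda$, $\partial_t\Psi\ge0$, $|D\Psi|\le\Lambda$ and $|DP|\le\Lambda\partial_tP$. Then $\theta\ge c(t-t_*)^p$ there, with $c,p>0$ depending only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $\zeta=(t-t_*)^p$, $p\ge2$, and consider a minimum point of $\theta/\zeta$ in $\{t>t_*\}$. It suffices to show that $\theta\ge1/(2\Lambda)$ there. Suppose not. If $t_i\ne0$, then $\lambda_i=-p\theta/(t-t_*)$, so $\mu_i<0$. By \eqref{alg}, $\sum f_it_i^2\ge3T/(4n)$. Now \eqref{Jnu} and \eqref{Lm} give
\[
\Lambda+2\phi S\ge\frac{\cL\theta}\theta\ge\frac{\cL\zeta}\zeta\ge p\phi S+\frac{pT}{(t-t_*)^2}\Big(\frac{3(p-1)}{4n}-1\Big).
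\]
This is false for large $p$.
\end{proof}

\section{Curvature estimate}

This section and Lemma \ref{ident} use only that $f$ is positive, symmetric, concave and homogeneous of degree one on a convex cone, with $f_i>0$ and $T\ge1$. They therefore apply to the functions of Theorem \ref{T3}.

\begin{lemma}\label{simons}
Let $\Sigma$ satisfy \eqref{E}, and let $W\ge\lambda_1$ be a $C^2$ function on $\Sigma$. At a point where $W=\lambda_1$,
\[
\cJ W+4f_1\frac{t_1}tW_1\ge(D^2\Psi+TD^2P)(e_1,e_1)+4\frac{t_1}tE\cdot e_1+\lambda_1^2S+\mathcal C,
\]
where $\mathcal C=2\sum_{\lambda_i<\lambda_1}\frac{f_i-f_1}{\lambda_1-\lambda_i}W_i^2\ge0$.
\end{lemma}

\begin{proof}
Let $c$ be the value of $t_1/t$ at the point. Transport the frame in parallel along the geodesic in direction $e_i$, with arclength $y$. Put $\xi=e_1+cye_i$ if $i>1$, and $\xi=e_1$ if $i=1$. The function $W|\xi|^2-h(\xi,\xi)$ has a minimum at $y=0$. Hence $W_i=h_{11i}$, $W_{11}\ge h_{1111}$, and
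\[
W_{ii}\ge h_{11ii}+4ch_{ii1}-2c^2(\lambda_1-\lambda_i)\qquad(i>1).
\]
We sum with weights $f_i$, using \eqref{diff}, $\phi_1=-c\mu_1$ and $\sum f_i(\lambda_1-\lambda_i)=T\mu_1-S$:
\begin{equation}\label{s1}
\sum f_iW_{ii}\ge\sum f_ih_{11ii}+4c(E\cdot e_1-f_1W_1)+2c^2T\mu_1+2c^2S.
\end{equation}
Differentiating $t\phi=\theta$ twice gives
\[
\phi_{11}=-\nabla t\cdot\nabla W/t-\lambda_1\mu_1\phi+2c^2\mu_1 .
\]
Now differentiate \eqref{E} twice. By concavity, the second derivative formula of \cite{An,Ge} and the Codazzi equation,
\[
\sum f_ih_{ii11}\ge(D^2\Psi+TD^2P)(e_1,e_1)+\lambda_1E\cdot\nu-T\phi_{11}+\mathcal C .
\]
Insert this and $h_{11ii}=h_{ii11}+\lambda_1^2\lambda_i-\lambda_1\lambda_i^2$ into \eqref{s1}. The two terms $\pm2c^2T\mu_1$, which are singular as $t\to0$, cancel. The lemma follows from \eqref{basic}.
\end{proof}

\begin{thm}\label{pog}
Let $U\subset\R^n$ be bounded and open, or let $U=\T$. Let $v$ be a smooth solution of \eqref{E} near $\overline U$, and let $w\in C^2(\overline U)$. Suppose that in $U$
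\[
\Lambda^{-1}\le v<w,\qquad |Dv|\le\Lambda,\qquad\|w\|_{C^2}\le\Lambda,\qquad\mu[w]-\Lambda^{-1}\in\Gamma_k .
\]
Suppose also that $\Psi$, $P$ and their first two derivatives are bounded by $\Lambda$ on the graph of $v$. Then there are $b,C$, depending only on $n$ and $\Lambda$, such that
\[
\sup_U(w-v)^b\lambda_1\le C\Big(1+\sup_{\partial U}(w-v)^b\lambda_1^+\Big).
\]
\end{thm}

\begin{proof}
Put $\zeta=w(x)-t$, and let $\bar\nu,\bar\theta,\bar h$ belong to the graph of $w$ over the same point $x$. The vectors
\[
\bar e_i=e_i-\frac{e_i\cdot\bar\nu}{1+\nu\cdot\bar\nu}(\nu+\bar\nu)
\]
form an orthonormal frame of that graph. They satisfy $|\bar e_i-e_i|\le C|\zeta_i|$ and $D^2\zeta(\bar e_i,\bar e_i)=\bar h(\bar e_i,\bar e_i)/\bar\theta$. The diagonal of a symmetric matrix is a convex combination of permutations of its eigenvalues, and $\sum f_i\xi_i\ge f(\xi)>0$ for $\xi\in\Gamma_k$. Hence $\sum f_i(\bar h(\bar e_i,\bar e_i)+\bar\theta/w)\ge T/\Lambda$. Since $t<w$, \eqref{Lm} gives
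\begin{equation}\label{Lz}
\cL\zeta\ge\frac T\Lambda-CS-C\sum f_i|\zeta_i|\ge\frac T{2\Lambda}-CS-C\sum f_i\zeta_i^2 .
\end{equation}

Choose $a=a(\Lambda)>0$ with $\theta\ge2a$. We may assume that $\zeta^b\lambda_1/(\theta-a)$ attains its maximum $M_0$ at an interior point where $\lambda_1\ge1$. It suffices to bound $\zeta\lambda_1$ there. Put
\[
W=M_0(\theta-a)\zeta^{-b},\qquad q_i=\frac{\theta_i}{\theta-a},\qquad z_i=\frac{\zeta_i}\zeta,\qquad p_i=\frac{W_i}W=q_i-bz_i .
\]
By \eqref{Jnu}, \eqref{Lz} and $S+|E|\le CT$,
\begin{align*}
\frac{\cJ W}W&=\frac{\cJ\theta-a\cJ1}{\theta-a}-b\frac{\cL\zeta}\zeta+\sum f_i(p_i^2-q_i^2+bz_i^2)\\
&\le CT-aQ-\frac{bT}{2\Lambda^2}+\frac{CbS}\zeta+\sum f_i(p_i^2-q_i^2+C_1bz_i^2).
\end{align*}
By Lemma \ref{simons}, $\cJ W/W\ge-CT-Cf_1|p_1|+\lambda_1S+\mathcal C/\lambda_1$. Fix $b\ge4C_1$ large. If $\zeta\lambda_1\ge Cb$, we obtain
\begin{equation}\label{p1}
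aQ+T+\mathcal C/\lambda_1\le Cf_1|p_1|+\sum f_i(p_i^2-q_i^2+C_1bz_i^2).
\end{equation}

Let $I=\{i: f_i\le10f_1\text{ or }\lambda_i\le-\lambda_1/10\}$. Since $C_1bz_i^2\le\frac12(p_i^2+q_i^2)$, the terms with $i\notin I$ sum to at most $\frac32\sum_{i\notin I}f_ip_i^2\le\mathcal C/\lambda_1$. For $i\in I$ we have
\[
f_i\lambda_1^2\le100\sum f_j\lambda_j^2\le C(Q+T).
\]
Also $|q_i|\le C|\lambda_i|$. For any $\ep>0$, the remaining terms on the right of \eqref{p1} are therefore at most
\[
\sum_{i\in I}f_i(\ep q_i^2+C_\ep\zeta^{-2})\le\big(C\ep+C_\ep(\zeta\lambda_1)^{-2}\big)(Q+T).
\]
Taking $\ep$ small, we get $\zeta\lambda_1\le C$.
\end{proof}

\section{The periodic problem}

\begin{prop}\label{torus}
Let $\Psi>0$ and $q$ be smooth on $\T\times(0,\infty)$, with $\partial_t\Psi\ge0$ and $\partial_tq>0$. Let $P=p(q)$, where $p\ge0$ is smooth and nondecreasing. Then \eqref{E} has a unique smooth positive solution on $\T$, and it depends smoothly on parameters. On its graph, $\cJ\varphi<0$ implies $\varphi>0$.
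\end{prop}

\begin{proof}
Uniqueness follows from the comparison principle. By \eqref{Jnu}, $\cJ\theta<0$. The maximum principle for $\varphi/\theta$ then gives the last assertion and the invertibility of $\cJ$.

We use the continuity method with data $sP$ and $\Psi_s=(1-s)f(1,\dots,1)+s\Psi$, starting from $v=1$. At a maximum of $v$ we have $\Psi_s\le f(1,\dots,1)/v$, and at a minimum $1/v\le P+\Psi_s$. By monotonicity, $C^{-1}\le v\le C$. Lemma \ref{grad} with $t_*=0$ bounds $Dv$. Theorem \ref{pog} with $w$ a large constant bounds $\lambda_1$. So $\mu-sP$ stays in a compact subset of $\Gamma_k$, and the Evans--Krylov and Schauder estimates \cite{GT} complete the proof.
\end{proof}

\section{The comparison function}

\begin{thm}\label{comp}
Let $k\ge2$ and $\Gamma\in C^{1,\alpha}$ with $1-2/k<\alpha<1$. Let $u\in C^0(\overline\Omega)$ be a positive viscosity subsolution of \eqref{P} vanishing on $\Gamma$, and let $x_0\in\Omega$. Then there is $w\in C^\infty(\overline\Omega)$, admissible on $\{w>0\}$, with $w<0$ on $\Gamma$ and $w(x_0)>u(x_0)$.
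\end{thm}

Condition \eqref{mono} is not assumed here.

\subsection{The penalized problem}
Fix a closed ball $B\subset\Omega$ centered at $x_0$. Fix a smooth function $\Psi_0(x)$, supported in $B$, with
\[
\Psi_0(x_0)>0,\qquad0\le\Psi_0\le\tfrac12\min\{1,\psi(x,u)/u\}.
\]
Choose $d\in C^{1,\alpha}(\T)$, positive in $\Omega$ and negative outside $\overline\Omega$, with $|Dd|\ge2$ on $\Gamma$. Choose $\omega_0\in C^\infty(0,\infty)$ with $\omega_0(0^+)=\omega_0'(0^+)=0$ and
\[
0<\omega_0''\le1,\qquad\omega_0(u)\le d\ \text{ in }\Omega,\qquad\omega_0(H)\le\tfrac12\min_Bd .
\]
This is possible because $\inf\{d(x):u(x)\ge t\}$ is positive and nondecreasing for $t>0$.

We choose small parameters $r$, $\tau$, $\ep$ in this order, and let $s\in[0,1]$. \emph{Constants $C,c$ are independent of all four. Constants $K$ may depend on $r$ and $\tau$, but not on $\ep$ or $s$.}

Let $j_r$ be a radial mollifier at scale $r$. Take $\delta=Cr^{1+\alpha}$ such that $|d*j_r-d|\le\delta/2$, and put
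\[
d_s=d*j_r+(1-2s)\delta,\qquad \ell=\delta/(4H),\qquad M=r^{\alpha-1}.
\]
Then $\|d_s\|_{C^{1,\alpha}}\le C$, $|D^2d_s|\le CM$, $d_0\ge d+\delta/2$ and $d_1\le d-\delta/2$.

Let $\omega=\omega_0+\omega_1$, where $\omega_1$ is smooth and concave, $\omega_1=\ell t$ for $t\ge\tau/2$, and $\omega_1(0^+)=-\infty$. Thus $\omega'\ge\ell$, $\omega''\le1$ and $\omega\le\omega_0+\ell t$. Let $w_s$ be the solution given by Proposition \ref{torus} for
\[
q=\omega(t)-d_s(x),\qquad P=e^{q/\ep},\qquad\Psi=\ep+(1-s)\Psi_0\le1,
\]
and let $\Sigma$ be its graph.

Finally, put $\rho(x,t)=(d_s*j_t)(x)-\ell t$. For $0<t\le H$ and $i=2,3$, the usual estimates for mollifiers give
\begin{equation}\label{rho}
|\rho-d_s+\ell t|\le Ct^{1+\alpha},\quad|D\rho-(Dd_s,-\ell)|\le Ct^\alpha,\quad|D^i\rho|\le Ct^{1+\alpha-i}.
\end{equation}

\begin{lemma}\label{pos}
For small $r$, $\tau\le\delta$ and $\ep$, the following hold on $\Sigma$.
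\begin{enumerate}
\item[(i)] $P\ge1$ where $t\le\tau$, and $t<\tau$ where $d_s\le0$.
\item[(ii)] $1/K\le t\le H$ and $\theta\ge1/K$. For each $\eta>0$, $\theta\ge c(\eta)$ where $t\ge\eta$.
\item[(iii)] $|\rho|\le Ct^{1+\alpha}$ where $t\ge\tau/2$.
\item[(iv)] Over $B$ we have $t\ge c$ and $P+|DP|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\omega^{-1}(d_s)$, so that $P\le1$ exactly where $t\le\chi$. We have $\chi\le C$, $|D\chi|\le C/\ell$ and $D^2\chi\ge-C(M/\ell+\ell^{-3})I$, all independently of $\tau$.

Choose a smooth $g$ with $g(y)=y^2/2$ for $y\le\tau$, $0\le g''\le1$ and $g'\le2\tau$. Put $v=\sqrt{2g(\chi)}$. Then $v\le\chi$, $v\le C\sqrt\tau$ and $|Dv|\le|D\chi|$. For small $\tau$,
\[
\tfrac12D^2(v^2+|x|^2)\ge I+g'D^2\chi\ge\tfrac12I,
\]
and \eqref{matrix} gives $\mu[v]\ge(1+|Dv|^2)^{-3/2}/(2v)\ge2$. So $v$ is a subsolution and $w_s\ge v\ge1/K$. Where $w_s\le\tau$ we have $v=\chi$, and hence $P\ge1$.

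At a positive maximum of $w_s-\chi$, \eqref{touch} gives $P<\mu_1[w_s]\le\mu_1[\chi]\le K$. Therefore
\begin{equation}\label{above}
w_s\le\chi+K\ep .
\end{equation}
Since $\chi<\tau/2$ where $d_s\le0$, this proves (i). The height bound now gives $t\le H$. The rest of (ii) follows from Lemma \ref{grad}, using $\omega'\ge\ell$ everywhere and $\omega'\ge\omega_0'(\eta/2)$ for $t\ge\eta/2$.

For $t\ge\tau/2$, \eqref{above} gives $d_s\ge\omega(t)-K\ep\ge\ell t$, so $\rho\ge-Ct^{1+\alpha}$. Suppose next that $\rho-bt^{1+\alpha}$ has a positive maximum on $\Sigma$, with $b$ large. At that point $t$ is small. Also $P<1$, since otherwise $d_s\le\ell t+t^2/2$ and $\rho\le Ct^{1+\alpha}$. Hence $S\le2T$. By \eqref{Lm}, \eqref{Lt} and \eqref{rho},
\[
\cL(\rho-bt^{1+\alpha})\ge Tt^{\alpha-1}\big(b(1-\alpha-2t)-C\big)>0,
\]
a contradiction. So $\rho\le Ct^{1+\alpha}$ on all of $\Sigma$. This proves (iii), and shows that $t\ge c$ over $B$. Finally $q\le\omega_0(H)+\ell H-d_s\le-c$ over $B$, which gives (iv).
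\end{proof}

\subsection{Barrier construction}
Fix $a\in(0,1)$ with $2a\sup|Dd|\le1$, and put $N=32/a$ and $\beta=\alpha/2$. Below we fix a small $\eta$ and then a large $A_0$, both independent of $r,\tau,\ep,s$.

Let $0\le\vartheta(t)\le1$ be a cutoff function, equal to $1$ on $[\tau,\eta]$, supported in $[\tau/2,2\eta]$, and depending only on $\eta$ for $t\ge\eta$. Let $A(t)\ge A_0$ be smooth, equal to $A_0$ for $t\ge\tau$ and to a constant $A_1=A_1(r,\tau)$ for $t\le\tau/2$. Define
\[
m=a+\vartheta(t)\Big(N\frac{\rho^2}{t^2}-t^\beta\Big),\quad Z=A(t)\mathbf e-D\rho,\quad Y=Z-m\nu,\quad\Theta=Y\cdot\nu .
\]
By Lemma \ref{pos}, for small $\eta$ we have $a/2\le m\le2a$ on $\Sigma$, and $t>\eta$ over $B$.

We can arrange that on $\Sigma$
\begin{equation}\label{trans}
Y\cdot Dq\ge1,\qquad D^2q\ge-CM\,(Y\cdot Dq)\,I .
\end{equation}
Indeed, $Y\cdot Dq\ge D_x\rho\cdot Dd_s-1+(A-C)\omega'$.
\begin{itemize}
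\item If $\tau/2\le t\le\eta$, then $|d_s|\le C\eta$ by Lemma \ref{pos}(iii). So $x$ is close to $\Gamma$, and $D_x\rho\cdot Dd_s\ge3$ for small $\eta$ and $r$.
\item If $t\ge\eta$, then $\omega'\ge\omega_0'(\eta)$, and we take $A_0$ large.
\item If $t\le\tau/2$, then $\omega'\ge\ell$ and $|D^2q|\le K$. We take $A_1$ so large that $Y\cdot Dq\ge1+|D^2q|$.
\end{itemize}
In the first two cases $\omega''\ge0$, so $D^2q\ge-CMI$.

\begin{lemma}\label{barrier}
Put $\mathcal G=T+\frac{TP}{2\ep}Y\cdot Dq$. For suitable $\eta$, $A_0$ and small $\ep$, we have $\cJ\Theta\le-\mathcal G$ on $\Sigma$. Where $\lambda_1\ge0$, we also have $\cJ\Theta+4f_1\frac{t_1}t\Theta_1\le-\mathcal G$.
\end{lemma}

\begin{proof}
By \eqref{Jnu} and the product rule,
\begin{align*}
\cJ\Theta={}&-E\cdot Y-\frac{T\phi}t(A-\partial_t\rho)-2\sum f_i\lambda_i(D_{e_i}Z)\cdot e_i\\
&+\nu\cdot\cL Z-\cL m-mQ+2m\phi S .
\end{align*}
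Since $\phi\le1/t$, the third term is at most $\frac a4Q+CT(|DZ|^2+|DZ|/t)$. Next,
\[
\Theta_1=\lambda_1(\rho_1-At_1)+(D_{e_1}Z)\cdot\nu-m_1.
\]
If $\lambda_1\ge0$, then $\lambda_1^2\le\mu_1^2$ and
\[
4f_1\frac{t_1}t\Theta_1\le\frac a8Q+Nf_1\frac{\rho_1^2}{t^2}+\frac{4T|DZ|}t-4f_1\frac{t_1m_1}t .
\]
Let $\iota=0$ for the first assertion and $\iota=1$ for the second. Since $D\Psi$ is horizontal, $|D\Psi\cdot Y|\le C$ independently of $A$. As $m\ge a/2$, we obtain
\begin{equation}\label{b1}
\cJ\Theta+4\iota f_1\frac{t_1}t\Theta_1\le-\frac{TP}\ep Y\cdot Dq-\frac{AT\phi}t+\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal R={}&CT\Big(1+|DZ|^2+\frac{|DZ|}t\Big)+|\cL Z|+\frac{CS}t+\frac{T\phi}t\partial_t\rho\\
&-\cL m+\iota f_1\Big(N\frac{\rho_1^2}{t^2}-\frac{4t_1m_1}t\Big).
\end{align*}

\emph{Case 1: $P\ge\sqrt\ep$.} For small $\ep$ we have $\mathcal R+T\le KT(1+P)\le TP/(2\ep)$, which suffices.

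In the remaining cases $P<\sqrt\ep$. Then $t>\tau$, $A=A_0$ and $S\le2T$, and $\mathcal R$ does not depend on $A_0$.

\emph{Case 2: $P<\sqrt\ep$ and $t<\eta$.} By \eqref{rho} and \eqref{Lm}, the first line of $\mathcal R$ is at most $CTt^{\alpha-2}$. The function $y=\rho/t$ satisfies $|y|\le Ct^\alpha$, $|Dy|\le C/t$ and $|\cL y|\le CT/t^2$. Since $y_i=(\rho_i-yt_i)/t$,
\[
\cL y^2=2\sum f_iy_i^2+2y\cL y\ge f_1\rho_1^2/t^2-CTt^{\alpha-2},\qquad|(y^2)_1|\le Ct^{\alpha-1}.
\]
With \eqref{Lt}, this gives
\[
\mathcal R\le CTt^{\alpha-2}+\beta t^{\beta-2}\big(-T+\iota(3+\beta)f_1\big).
\]
Here $f(\mu-P)=\ep$. If $\lambda_1\ge0$, then $\mu_1-P\ge\phi-\sqrt\ep\ge1/K$, so \eqref{quarter} applies. Hence, for small $\eta$,
\[
\mathcal R\le T\Big(Ct^{\alpha-2}-\frac{\beta(1-\beta)}4t^{\beta-2}\Big)\le-T .
\]

\emph{Case 3: $P<\sqrt\ep$ and $t\ge\eta$.} Now $\eta$ is fixed, so $\mathcal R\le CT$ and $\phi/t\ge c$. We take $A_0$ large in \eqref{b1}.
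\end{proof}

\subsection{Curvature bound}
By Proposition \ref{torus} and Lemma \ref{barrier}, $\Theta>0$. Suppose that $M_1=\max\lambda_1/\Theta$ is positive, and apply Lemma \ref{simons} to $W=M_1\Theta$ at a maximum point. The terms containing derivatives of $\Psi$ are at least $-C$, by Lemma \ref{pos}(iv). For the terms containing $P$, completing the square and using \eqref{trans} gives
\[
D^2P(e_1,e_1)+4\frac{t_1}tP_1\ge\frac P\ep\Big(D^2q(e_1,e_1)-\frac{4\ep}{t^2}\Big)\ge-CM\frac P\ep\,Y\cdot Dq .
\]
Thus $-M_1\mathcal G\ge-CM\mathcal G$, and so $\lambda_1\le CM\Theta$ on $\Sigma$. Since $\Theta\le C$ and $t\ge c$ over $B$,
\begin{equation}\label{curv}
\mu_1\le CM\quad\text{over }B.
\end{equation}

\subsection{Proof of Theorem \ref{comp}}
We first show that $w_0\ge u-\delta$. Otherwise $u-w_0$ has a maximum larger than $\delta$ at a point of the compact set $\{u\ge\delta\}$. There $q\le\omega(u)-d_0\le-\delta/4$, because $u\le H$. For small $\ep$ it follows that
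\[
P\le\theta\delta/H^2\le\theta(1/w_0-1/u).
\]
Testing $u$ with a vertical translate of $w_0$, we get
\[
\frac{\psi(x,u)}u\le f(\mu[w_0]-P)=\ep+\Psi_0\le\ep+\frac{\psi(x,u)}{2u}.
\]
This is false for small $\ep$.

Next, by Lemma \ref{ident}, $\varphi=\theta\,\partial_sw_s$ satisfies
\[
\cJ\varphi=-\Psi_0+2\delta TP/\ep<-\Psi_0+4\delta\mathcal G .
\]
Hence $\cJ(\varphi+4\delta\Theta)<-\Psi_0$, and $\varphi>-4\delta\Theta$ for every $s$.

Fix $0\le\xi\in C_c^\infty(\{\Psi_0>0\})$ with $\xi(x_0)=1$. For $s\le1/2$ we have $\Psi\ge c$ on the support of $\xi$. There $T\le CM^{k-1}$ by \eqref{alg} and \eqref{curv}, and $\cJ\xi\ge-CT$ by \eqref{Lm} and Lemma \ref{pos}(iv). So $\cJ\xi\ge-CM^{k-1}\Psi_0$ on $\Sigma$. Proposition \ref{torus} now gives
\[
\varphi>cM^{1-k}\xi-4\delta\Theta\qquad(s\le1/2).
\]
At $x_0$ we have $c\le\theta\le1$ and $\Theta\le C$. Integrating in $s$, we find
\[
w_1(x_0)-\delta\ge u(x_0)+cr^{(k-1)(1-\alpha)}-Cr^{1+\alpha}.
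\]
Since $(k-1)(1-\alpha)<1+\alpha$, the right side exceeds $u(x_0)$ for small $r$.

Put $w=w_1-\delta$. On $\Gamma$ we have $d_1<0$, so $w<\tau-\delta\le0$. Where $w>0$, we have $\mu[w]\ge\mu[w_1]\in\Gamma_k$. \qed

\section{Viscosity solutions}

In Sections 6 and 7, $\Psi=\psi/t$.

\subsection{Proof of Theorem \ref{T2}(a)}
If $k=1$, the equation is quasilinear, and the gradient bound implies all interior estimates \cite{GT}. Let $k\ge2$. We may assume $\alpha<1$. By stability, $u$ is a viscosity solution. Given $x_0\in\Omega$, take $w$ from Theorem \ref{comp}.

The set $\{w\ge0\}$ is compact in $\Omega$, so $u_j\ge c>0$ on it for large $j$. Theorem \ref{pog} applies on $U_j=\{w>u_j\}$, with $\Lambda$ independent of $j$ and with zero boundary term. Since $w-u_j\ge c$ near $x_0$, the curvatures of $u_j$ are uniformly bounded there. The Evans--Krylov and Schauder estimates show that $u$ is smooth near $x_0$. \qed

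\subsection{Approximation}
Assume \eqref{mono}, and let $\Omega$ be any bounded domain. Then $\psi\le Ct$ on $\overline\Omega\times(0,1]$. Let $\Delta$ be the regularized distance to $\Gamma$ \cite[Chapter VI]{St}. It is smooth in $\Omega$, comparable to the distance, and satisfies $|D\Delta|+\Delta|D^2\Delta|\le C$. For small $\ep$ we have $\kappa[\ep\Delta]\ge1/2$. So \emph{$\ep\Delta$ is always a smooth subsolution of \eqref{P}}.

Using a cutoff in $x$, extend $\Psi$ from $\overline\Omega\times(0,\infty)$ to $\T\times(0,\infty)$, keeping $\Psi>0$ and $\partial_t\Psi\ge0$. For $j\ge2$, choose a smooth $\chi_j\ge1/j$ on $\T$, equal to $1/j$ outside $\Omega$ and to $H+1$ on $\Omega_j=\{x\in\Omega:\operatorname{dist}(x,\Gamma)>1/j\}$. Let $p$ be smooth and nondecreasing, and zero exactly on $(-\infty,0]$. Put $P=N_jp(t-\chi_j)$, with $N_j$ so large that $\chi_j+1/j$ is a supersolution of \eqref{E}.

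The solution $u_j$ of Proposition \ref{torus} satisfies $u_j\le2/j$ outside $\Omega$, and hence $u_j\le H$. It is therefore a subsolution of $f(\mu)=\Psi$ in $\Omega$ and a solution in $\Omega_j$.

Let $\overline u\in C^0(\overline\Omega)$ be a positive viscosity supersolution in $\Omega$. Let $\underline u$ be a viscosity subsolution on an open subset of $\Omega$, vanishing continuously on its boundary. The comparison principle gives, uniformly,
\begin{equation}\label{sand}
\underline u-o(1)\le u_j\le\overline u+2/j .
\end{equation}
For the first inequality, note that $\{\underline u\ge\eta\}\subset\Omega_j$ for each $\eta>0$ and large $j$.

\begin{lemma}\label{limit}
Suppose that for each $\eta>0$, the sets $\{u_j\ge\eta\}$ lie in a fixed compact subset of $\Omega$ for large $j$. Then a subsequence converges to a viscosity solution of \eqref{P} that satisfies the hypothesis of Theorem \ref{T2}(a).
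\end{lemma}

\begin{proof}
By \eqref{sand} with $\underline u=\ep\Delta$, the $u_j$ have positive lower bounds on compact sets. Lemma \ref{grad} then gives locally uniform gradient bounds. By assumption, any limit tends to zero at $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
By \eqref{sand}, $u_j$ converges uniformly to any given viscosity solution $u$. So $u$ is unique, Lemma \ref{limit} applies, and part (a) shows that $u$ is smooth.
\end{proof}

\subsection{A singular solution}
We now prove the last statement of Theorem \ref{T2}. Let $k\ge3$ and $a=2-2/k\in(1,2)$. Write $x=(y,z)\in\R^{k-1}\times\R^{n-k+1}$, and put
\[
\Omega=\{|x|^2<1+|y|^a\},\qquad\overline u=\sqrt{1+|y|^a-|x|^2}.
\]
On $\Gamma$ we have $x\cdot D(|x|^2-|y|^a)=2+(2-a)|y|^a>0$. So $\Omega$ is a bounded starshaped domain of class $C^{1,1-2/k}$.

If a $C^2$ function $v$ touches $\overline u$ from below, then $D^2_z(v^2+|x|^2)\le0$ at the contact point. By \eqref{matrix}, $\mu[v]$ has at most $k-1$ positive entries, so it is not in $\Gamma_k$. Thus $\overline u$ is a supersolution for every $\psi$.

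Let $V=\frac12|y|^a(1+c_1|z|^2)$, where $c_1>0$ is so small that $V\le|y|^a$ on $\overline\Omega$. For $y\ne0$,
\[
D_y^2V\ge\tfrac12a(a-1)|y|^{a-2}I,\quad D_z^2V=c_1|y|^aI,\quad|D_yD_zV|\le Cc_1|y|^{a-1}.
\]
For small $c_1$ it follows that $D^2V\ge c\operatorname{diag}(|y|^{a-2}I_{k-1},|y|^aI_{n-k+1})$. Since $(a-2)(k-1)+a=0$, we get $\sigma_k(D^2V)\ge c$.

Put $\underline u=\sqrt{1+V-|x|^2}$ on the part of $\Omega$ where this is positive. As $|\underline uD\underline u|\le C$, we have $\theta\ge c\underline u$. By \eqref{matrix},
\[
f(\mu[\underline u])\ge c\theta^3/\underline u\ge c_2\underline u^2\qquad(y\ne0).
\]
No $C^2$ function touches $\underline u$ from above where $y=0$. So $\underline u$ is a subsolution for $\psi=c_2t^3$, which satisfies \eqref{mono}.

By \eqref{sand} and Lemma \ref{limit}, there is a solution $u$ satisfying both (a) and (b), with $\underline u\le u\le\overline u$. Near the origin,
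\[
\tfrac12|y|^a\le u^2+|x|^2-1\le|y|^a .
\]
Hence $u\notin C^{1,\beta}_{\rm loc}(\Omega)$ for any $\beta>1-2/k$. \qed

\section{The boundary condition}

We prove Theorem \ref{T1}. Uniqueness was shown in Section 6. Let $d$ now denote the distance to $\Gamma$. Both barriers below are modeled on those of Serrin \cite{Se}.

\subsection{Sufficiency}
Assume \eqref{serrin}. By Theorem \ref{T2}(a), it suffices to verify the hypothesis of Lemma \ref{limit}. Fix $\eta>0$ and put
\[
G(d)=\eta+N^{-1}\log(1+d/d_0)\qquad\text{on }\{0\le d\le d_0(e^{NH}-1)\}.
\]
We take $N$ large, and then $d_0$ so small that this collar is thin and $G'\ge1$. For large $j$ we have $u_j\le G$ on the boundary of the collar. It is enough to prove the same inside.

Suppose that $u_j-G$ has a positive maximum at $x$, and let $y\in\Gamma$ be the nearest point. The graph of $G(d)$ has principal curvatures $-G'\theta\kappa_i'/(1-d\kappa_i')$ and $G''\theta^3\le-N\theta/2$. Also $d\le2\theta$ and $0\le1-G'\theta\le\theta^2$. By \eqref{touch}, with $C$ depending on $\eta$ but not on $N$,
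\[
f(-\kappa'+C\theta,-N\theta/4)\ge\Psi(x,\eta)>0,\qquad \Psi(x,\eta)\ge\Psi(y,0^+)-C\theta .
\]
Move along the segment from $(-\kappa'+C\theta,-N\theta/4)$ to $(-\kappa',0)$. The last entry stays nonpositive. By \eqref{alg}, the derivative of $f$ is at least $(\frac N{4n}-C)\theta T$ while we remain in $\Gamma_k$. For large $N$, $f$ increases, so the segment stays in $\Gamma_k$, and $f(-\kappa',0)>\Psi(y,0^+)$. This contradicts \eqref{serrin}.

\subsection{Necessity}\label{nec}
Suppose that \eqref{serrin} fails at $0\in\Gamma$, so that $k<n$. Let $u$ be a viscosity solution. It is smooth by Theorem \ref{T2}(b).

On a ball $B_{R_0}(z)\subset\Omega$, the function $v=\sqrt{(R_0^2-|x-z|^2)/2}$ has
\[
\mu[v]=\frac\theta{2v}(1,\dots,1,\theta^2),\qquad \frac\theta v\ge\frac1{R_0}.
\]
Since $k<n$, it is a subsolution for small $R_0$. By comparison,
\begin{equation}\label{sqrt}
u\ge c\sqrt d\quad\text{near }\Gamma .
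\end{equation}

Take principal coordinates $(x',x_n)$ at $0$, with $x_n$ along the interior normal. Choose $\ep>0$ and a small $R_1$ such that $f(-\kappa'-2\ep,-2\ep)>\Psi(x,t)$ for $|x|,t\le3R_1$. Put
\[
g=x_n-\tfrac12\sum_{i<n}(\kappa_i'+\ep)x_i^2,\qquad U=\{|x'|\le R_1,\ 0<g\le R_1\}.
\]
Then $U\subset\Omega$, and $d\ge c(g+|x'|^2)$ on $U$. Let $\omega(t)=\ep\int_\tau^ty\log(y/\tau)\,dy$ and $s_0=\omega(L\tau)$. For $0<s\le s_0$, consider the graphs
\[
\Sigma_s=\{(x,t): g(x)-\omega(t)=s,\ |x'|\le R_1,\ \tau\le t\le L\tau\}.
\]

The ratio $s_0/(L\tau)^2$ is independent of $\tau$ and tends to infinity with $L$. By \eqref{sqrt}, we can fix $L$ large and then take $\tau$ small so that $u>L\tau$ at all points of $U$ with $g\ge s_0$ or $|x'|=R_1$. Then $\Sigma_{s_0}$ lies strictly below the graph of $u$, and so do the top and lateral edges of every $\Sigma_s$.

Put $\Phi=g-\omega$. On $\Sigma_s$, $\mu$ consists of the eigenvalues of $|D\Phi|^{-1}(D^2\Phi+\frac{\omega'}tI)$ restricted to the tangent plane. Since $\omega'\ge0$ and $\omega''-\omega'/t=\ep$,
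\[
D^2\Phi+\frac{\omega'}tI\ge\operatorname{diag}(-\kappa'-\ep,0,-\ep).
\]
For small $R_1$ and $\tau$, $D\Phi$ is close to the unit vector in the direction $x_n$. Hence $f(\mu)\ge f(-\kappa'-2\ep,-2\ep)>\Psi$ on $\Sigma_s$.

Now decrease $s$. A first contact with the graph of $u$ cannot be interior, by \eqref{touch}. It cannot lie on the bottom edge either, since $\Sigma_s$ is vertical there. So $u(0,\dots,0,s)>\tau$ for all $s\in(0,s_0]$, and $u(0)\ge\tau$. This contradicts the boundary condition and completes the proof of Theorem \ref{T1}. \qed

\begin{exmp}\label{ex}
Let $k<n$ and $\Omega=B_3(0)$. We construct $\psi$ for which \eqref{P} has a smooth subsolution but no $C^2$ solution.

For $\Psi=t$, the annulus $\{1<|x|<3\}$ violates \eqref{serrin} at any $y$ with $|y|=1$. Construct $\tau$ and $\Sigma_s$ at $y$ as in Section \ref{nec}, with $c/2$ in place of $c$ in \eqref{sqrt}. Consider the polygonal path from $(0,H+1)$ to $(0,\tau/2)$ and then to $(y,\tau/2)$. Let $\xi\ge0$ be smooth, equal to $1$ within distance $\iota$ of the path and to $0$ beyond distance $2\iota$. Put $\Psi=t+N\xi$, with $\iota$ small and then $N$ large. A subsolution $\ep\Delta$ lies below the support of $\xi$.

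Suppose $u$ is a $C^2$ solution. Since $\Psi=t$ for $|x|>1+2\iota$, we have $u\ge c\sqrt{|x|-1-2\iota}$ at such points near $y$. Also $\Psi=t$ on every $\Sigma_s$. For small $\iota$, the sliding argument above gives $u(y)\ge\tau$.

On the other hand, move a ball of radius $\iota$ along the path. It starts above the graph. At a first contact we would have $N\le f(\mu)\le n(1/\iota+4/\tau)$, which is false for large $N$. Hence $u(y)<\tau/2$, a contradiction.
\end{exmp}

\section{Constant curvature}

\begin{proof}[Proof of Theorem \ref{T3}]
Guan and Spruck \cite[Theorem 1.2]{GS} proved the following for every $\sigma\in(0,1)$ and small $\ep>0$. There is $u^\ep\in C^\infty(\overline\Omega)$ with $\kappa[u^\ep]\in\mathcal K$, $f(\kappa[u^\ep])=\sigma$, $u^\ep=\ep$ on $\Gamma$, and $\sqrt{1+|Du^\ep|^2}\le1/\sigma$.

Spherical caps with $\kappa=(1+\sigma)/2$ over the balls $B_s(x)$, $s\le d(x)$, cannot touch its graph from below. Hence
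\[
cd\le u^\ep\le\ep+d/\sigma .
\]

Let $\ep\le d(x_0)\le d_0$. Apply a dilation, which is a hyperbolic isometry, so that $d(x_0)=1$. Fix $L=L(\sigma)$ with $\sqrt{L-1/4}\ge3+1/\sigma$. If $d_0$ is small, the dilated domain contains a ball $B_{L+1/2}(z)$ that touches the boundary at the point nearest to $x_0$. Put
\[
w=\sqrt{L^2-|x-z|^2}-1 .
\]
Then $w(x_0)\ge u^\ep(x_0)+1$. On $\{w>0\}$ we have $\mu[w]=1/(Lw)$, $d\ge1/2$ and $u^\ep\ge c/2$. Theorem \ref{pog} on $\{w>u^\ep\}$, with $\Psi=\sigma/t$, gives $\kappa_1[u^\ep](x_0)\le C$. The constant is independent of $x_0$ and $\ep$.

Now undo the dilation, and apply Theorem \ref{pog} on $\{d>d_0\}$ with $w$ a large constant. The boundary term has just been bounded. Since $\sum\kappa_i\ge nf>0$, we obtain $|\kappa[u^\ep]|\le C$ on $\{d\ge\ep\}$. The Evans--Krylov and Schauder estimates allow us to let $\ep\to0$ along a subsequence.
\end{proof}

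\end{document}
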